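# Bethe Equations and the Quantum Cohomology of Moduli of Sheaves on the Projective Plane

Claude

*Autonomous unpublished manuscript*

## Abstract

For Nakajima quiver varieties, such as the Hilbert scheme of points in $\mathbb C^2$, the spectrum of quantum multiplication is governed by Bethe equations. The theory behind this uses a symplectic form and a quantum group. Neither is available for moduli spaces of sheaves on $\mathbb P^2$.

Our main result determines the small quantum cohomology ring of every fine moduli space of stable sheaves on $\mathbb P^2$, in every positive rank. It is the coordinate ring of the scheme of coprime triples of monic polynomials $Q_0,Q_1,Q_2$ such that $Q_i$ divides $Q_{i-1}^3-y_iQ_{i+1}^3$. In particular, this Bethe ansatz is complete. The proof combines the vertex with descendants and the Hall algebra of local $\mathbb P^2$.

The parameters $y_i$ are related to the Novikov variables by a mirror map. We show that it is trivial when the rank is at least two and prime to the degree, and we compute it for the Hilbert scheme of points.

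# Chapter 1. Introduction

This paper carries the Bethe ansatz description of curve counts from the affine plane to the projective plane, and to sheaves of any rank.

We begin with the affine case. The quantum cohomology of $\mathrm{Hilb}^n(\mathbb C^2)$ was computed in [23], and quantum multiplication by divisors on Nakajima varieties in [19]. Nekrasov and Shatashvili [20] predicted that the spectra of such rings are given by Bethe equations. In [1, 24], these equations appear as saddle point equations for quasimap counts with descendants. Dinkins [10] follows this route for $\mathrm{Hilb}^n(\mathbb C^2)$ at every slope, and leaves the existence and dominance of the saddle points as conjectures.

Less is known for $\mathbb P^2$. Graber [14] computed the quantum cohomology of $\mathrm{Hilb}^2(\mathbb P^2)$. Nesterov [21] expressed the Gromov–Witten invariants of moduli of sheaves on surfaces through sheaf counts on threefolds. We know of no published presentation of the ring for a general number of points or a general rank.

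Let $X$ be the moduli space of Gieseker-stable sheaves $F$ on $\mathbb P^2$ with rank $r>0$, degree $c_1$ and Euler characteristic $\chi$. We assume $\gcd(r,c_1,\chi)=1$ and $\dim X>0$. After a twist, $-r<c_1\le 0$. We use the following notation, with indices in $\mathbb Z/3$.

- $V_i=H^1(F(i-2))$ for $i=0,1,2$. The dimensions are $d=(r+2c_1-\chi,\ r+c_1-\chi,\ -\chi)$.
- A curve in $X$ has degree $\beta=(\deg V_i)\in\mathbb Z^3/\mathbb Zd$. It is recorded by $z^\beta=\prod z_i^{\beta_i}$, where $z^d=1$.
- $\mathbb F$ is a field of series in $z$, defined in Section 2.2.
- $y_0=(-1)^{d_0+d_1+d_2-1}z_0$, $\ y_1=(-1)^{d_1+d_2-1}z_1$, $\ y_2=(-1)^{d_2-1}z_2$.

**Definition 1.0.1.** The Bethe scheme $\mathscr B$ over $\mathbb F$ parametrizes pairwise coprime monic polynomials $Q_i(x)$ of degrees $d_i$, up to translation of $x$, such that
$$Q_i\ \big|\ Q_{i-1}^3-y_i\,Q_{i+1}^3,\qquad i=0,1,2. \tag{1.1}$$

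**Theorem 1.0.2** (Theorem 4.2.2, Proposition 4.3.1). *There is an isomorphism of rings*
$$\mathbb F[\mathscr B]\cong QH^*(X)\otimes\mathbb F ,$$
*where the Novikov variables are $q^\beta=z^\beta e^{\mu\cdot\beta}$ and $\mu$ is the mirror map of (2.2). It deforms the map sending the roots of $Q_i$ to the Chern roots of $V_i$. In particular, $\mathscr B$ is finite of length $\dim H^*(X)$.*

*If $r\ge2$ and $\gcd(r,c_1)=1$, then $\mu=0$. In that case a divisor $\sum k_ic_1(V_i)$ with $\sum k_id_i=0$ corresponds to $\sum k_is_i$, where $s_i$ is the sum of the roots of $Q_i$.*

In rank one, $X=\mathrm{Hilb}^n(\mathbb P^2)$ and $d=(n,n,n-1)$. Its nef cone is spanned by $H=c_1(V_1)-c_1(V_0)$ and $H'=nc_1(V_2)-(n-1)c_1(V_1)$. Write $q^\beta=q_1^{H\cdot\beta}q_2^{H'\cdot\beta}$.

**Theorem 1.0.3** (Section 5.2). *Let $n\geq 2$. Put $t=-q_2$, $g=1+t+\dots+t^{n-1}$ and $P=(-1)^nq_1g^3$. Then $QH^*(\mathrm{Hilb}^n(\mathbb P^2))\otimes\mathbb F$ is the coordinate ring of the scheme of pairwise coprime monic polynomials of degrees $n,n,n-1$, up to translation, with*
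$$Q_0\mid Q_1^3-PQ_2^3,\qquad Q_1\mid t^{n-1}Q_0^3+PQ_2^3,\qquad Q_2\mid Q_1^3-t^nQ_0^3 .$$
*The divisors are $H=s_1-s_0$ and $H'=ns_2-(n-1)s_1+3t\frac{g'}{g}(s_1-s_0)$.*

The equations (1.1) have a geometric meaning. Blow up $\mathbb P^2$ at the nine points where $x_i=0$ and $x_{i-1}^3=y_ix_{i+1}^3$, and remove the strict transform of the coordinate triangle. Then (1.1) says that $[Q_0:Q_1:Q_2]$ maps $\mathbb A^1$ into the resulting log Calabi–Yau surface. Virtual counts of such curves were matched with sheaf counts on local $\mathbb P^2$ in [2]. Theorem 1.0.2 gives an identity of rings in the same spirit.

We now describe the proof. Equations of type (1.1) for quiver gauge theories appear in [4, 6, 26]. It is not hard to see that quasimap counts satisfy them. The difficulty is completeness, because (1.1) has spurious solutions in which all three polynomials share a root.

We therefore impose a larger set of relations, $f*g=\pm z^{-a}g*f$, in the Hall algebra of [17]. Their verification for the vertex is a shift of summation, similar to the one in [28]. We then use Harder–Narasimhan filtrations twice. The Gieseker chamber bounds the dimension of the quotient. The attractor chamber of each cluster of colliding roots removes the spurious solutions. This second step rests on the emptiness of attractor moduli spaces for local $\mathbb P^2$, proved in [5]. We include a short proof of the form we need.

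Our results are in cohomology rather than $K$-theory, and we do not claim that $\mathscr B$ is reduced. When $\gcd(r,c_1)>1$, the series $\mu$ is defined by (2.2) but we do not evaluate it.

Chapter 2 recalls the quiver description of $X$ and the facts we quote about quasimaps. Chapter 3 solves the Hall algebra relations. Chapter 4 proves Theorem 1.0.2, and Chapter 5 treats the Hilbert scheme. Cohomology has rational coefficients, and degrees are complex degrees.

# Chapter 2. Quiver Representations and Quasimap Counts

This chapter collects the geometric input.

## 2.1 The quiver of local $\mathbb P^2$

Let $V=V_0\oplus V_1\oplus V_2$ have dimension vector $a$. Put $G_a=\prod GL(V_i)$ and $R_a=\bigoplus_i\mathrm{Hom}(V_i,V_{i+1})^{\oplus3}$. A point of $R_a$ is a triple $A_1,A_2,A_3$ of operators of degree one on $V$. The critical points of
$$W=\mathrm{Tr}\,A_1[A_2,A_3]$$
are the commuting triples, which we call *modules*.

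Write $R_a=R_a^+\oplus E_a^*$, where $R_a^+$ consists of the arrows $0\to1\to2$ and $E_a=\mathrm{Hom}(V_0,V_2)^{\oplus3}$. Then $W$ is the pairing of the component $p\in E_a^*$ with the commutator map $s:R_a^+\to E_a$. Let $\delta=(1,1,1)$, and set
$$\langle a,b\rangle=\sum a_ib_i-3a_0b_1-3a_1b_2+3a_0b_2,\qquad h_a(b)=\sum_i b_i(a_{i-1}-a_{i+1}).$$
If $a\notin\mathbb Z\delta$, the kernel of $h_a$ is spanned by $a$ and $\delta$.

Let $\vartheta(b)=\sum\vartheta_ib_i$ be a real linear form with $\vartheta(a)=0$. A representation is $\vartheta$-semistable if $\vartheta\ge0$ on its subrepresentations. It is stable if the inequality is strict for the proper nonzero ones.

**Lemma 2.1.1.** *Let $V$ be a $\vartheta$-stable module of dimension $a$, with $\vartheta_2\ge0\ge\vartheta_0$. Suppose that $a$ is neither a unit vector nor a multiple of $\delta$. Then $p=0$, the map $s$ is a submersion at $V$, and $\min(a_0,a_2)<a_1$.*

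*Proof.* Let $\ell$ be a linear combination of the $A_\nu$. Then $\ell^3$ is an endomorphism of $V$, hence a scalar. If it were nonzero, $\ell$ would be invertible and $a\in\mathbb Z\delta$. So $\mathfrak m^3V=0$, where $\mathfrak m=(A_1,A_2,A_3)$.

The space $\mathfrak m^2V_1\subset V_0$ is then a submodule with $\vartheta\le0$, so it vanishes. The space $V_2/\mathfrak mV_1$ is a quotient module with $\vartheta\ge0$, so it vanishes too. Hence $\mathfrak mV_2=\mathfrak m^2V_1=0$, which says $p=0$.

A covector $p'\in E_a^*$ annihilating the image of $ds$ gives a critical point $(V,p')$ of $W$. It is stable, since adding arrows only removes subrepresentations. So $p'=0$, and $s$ is a submersion.

Thus $s^{-1}(0)$ has dimension $\dim G_a-\langle a,a\rangle$ at $V$. It contains the orbit of $V$, so $\langle a,a\rangle\le1$. If $a_0=a_1+k$ and $a_2=a_1+l$ with $k,l\ge0$, then
$$\langle a,a\rangle=2a_1(k+l)+k^2+3kl+l^2 .$$
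This is at most $1$ only for the excluded vectors. ∎

**Corollary 2.1.2.** *Let $a\notin\mathbb Z\delta$ have at least two nonzero entries. Let $\eta'$ be a linear form with $\eta'(a)=0$ and $\eta'(\delta)\neq0$. For small $\epsilon>0$, no module of dimension $a$ is semistable for $\vartheta=-h_a-\epsilon\eta'$.*

*Proof.* A stable factor of such a module has dimension proportional to $a$. Since $\vartheta(a)=0$, we can rotate the labels so that $\vartheta_2\ge0\ge\vartheta_0$. For small $\epsilon$ this gives $a_0\ge a_1$ and $a_2\ge a_1$, contradicting Lemma 2.1.1. ∎

Now take $a=d$. Put $h=h_d$ and $\theta=h+\epsilon\eta$, where $\eta(d)=0$, $\eta(\delta)>0$ and $\epsilon>0$ is small. Then $\theta_2>0>\theta_0$, and $\theta$-semistability equals stability. Let $Y$ be the smooth projective quotient of the stable locus of $R_d^+$.

**Proposition 2.1.3** ([11, 18, 12]). *The map $F\mapsto(V_i)$ identifies $X$ with the zero locus of $s$ in $Y$. The Chern classes of the $V_i$ generate $H^*(X)$.*

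Let $\iota:X\to Y$ be the inclusion. Since $\iota^*$ is surjective, $\iota_*$ is injective by Poincaré duality. By Lemma 2.1.1, the section $s$ is transverse, so $c_1(X)\cdot\beta=3h(\beta)$.

Let $\mathcal H_a=H^*_{G_a}(pt)$, the ring of polynomials symmetric in the Chern roots of each $V_i$. A superscript $0$ denotes the part invariant under simultaneous translation of all Chern roots. Thus $\mathcal H_d^0$ is the equivariant cohomology of a point for $G_d/\mathbb C^\times$.

Fix $\sigma=\sum k_ic_1(V_i)$ with $k_i\in\mathbb Z$ and $\sum k_id_i=1$. Every translation-stable ideal $M\subset\mathcal H_d$ satisfies $M=M^0[\sigma]$. Put $N=\dim H^*(X)$, and fix homogeneous $\tau_1,\dots,\tau_N\in\mathcal H_d^0$ restricting to a basis of $H^*(X)$.

## 2.2 Quasimap counts

A quasimap to $X$ consists of bundles $\mathscr V_i$ of ranks $d_i$ on a curve, up to a common twist, and a generically stable section of $R_d^+$ with $s=0$; see [8]. Let $\mathbb C^\times$ act on $\mathbb P^1$ with equivariant parameter $u$. For $\tau\in\mathcal H_d^0$, the vertex with descendants is
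$$\mathsf V(\tau)=\sum_\beta z^\beta\,\mathrm{ev}_{\infty,*}\big(\tau(\mathscr V|_0)\cap[\mathsf{QM}^\beta_{\mathrm{ns}\,\infty}]^{\mathrm{vir}}\big).$$
The quasimaps are nonsingular at $\infty$, and the pushforward is defined by localization.

The fixed loci are indexed by Weyl orbits of cocharacters $\lambda$ of $G_d/\mathbb C^\times$, which record the splitting type of $\mathscr V$; see [25]. Let $\lambda$ take the values $\lambda^1>\dots>\lambda^m$ with multiplicities $a^1,\dots,a^m\in\mathbb N^3$. The fixed locus for $Y$ is the variety $F_\lambda$ of stable points of $R_d^+$ together with a filtration of type $(a^1,\dots,a^m)$. The fixed locus for $X$ is the zero locus of $s\in E^{\lambda\ge0}$ on $F_\lambda$, with the localized Euler class as its virtual class.

If $\beta$ is the degree of $\lambda$ and $\vartheta(d)=0$, then
$$\vartheta(\beta)=\sum_{j<m}(\lambda^j-\lambda^{j+1})\,\vartheta(a^1+\dots+a^j). \tag{2.1}$$
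So each degree has finitely many nonempty $F_\lambda$. Those with $\lambda\neq 0$ have $h(\beta)\ge0$ and $\theta(\beta)>0$.

Choose a basis $\beta',\beta''$ of $\mathbb Z^3/\mathbb Zd$ with $h(\beta')=0$, $\eta(\beta')>0$ and $h(\beta'')>0$. Put
$$w=z^{\beta'},\qquad v=z^{\beta''},\qquad \Lambda=\mathbb Q((w))[v^{\pm1}],\qquad \mathbb F=\mathrm{Frac}\,\Lambda .$$
The vertex has coefficients in $\Lambda((u^{-1}))$. It is homogeneous when $\deg z^\beta=3h(\beta)$. Hence
$$\mathsf V(1)=I_0\left(1+\frac{\mu}{u}+O(u^{-2})\right),\qquad I_0\in1+w\mathbb Q[[w]],\quad\mu\in wH^2(X)[[w]]. \tag{2.2}$$
We write $QH^*(X)$ for the small quantum cohomology ring at $q^\beta=z^\beta e^{\mu\cdot\beta}$.

**Theorem 2.2.1** ([7, 22, 24, 26, 27]).

*(a) There is an operator $\Psi=1+O(u^{-1})$ on $H^*(X)\otimes\Lambda((u^{-1}))$, the capping operator, such that $\widehat{\mathsf V}(\tau)=\Psi\,\mathsf V(\tau)$ is polynomial in $u$ for every $\tau$. The $z^0$ term of $\widehat{\mathsf V}(\tau)$ is $\tau|_X$.*

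*(b) The map $\kappa(\tau)=I_0^{-1}\widehat{\mathsf V}(\tau)|_{u=0}$ is a ring homomorphism $\mathcal H_d^0\to QH^*(X)$.*

Part (a) is the localization formula for the capped vertex. Part (b) combines two facts. First, the classes $\widehat{\mathsf V}(\tau)|_{u=0}$ are multiplicative for the product defined by three-point quasimap invariants. Second, by the wall-crossing formula of [27] and the dilaton and divisor equations, those invariants equal $I_0^{-1}$ times the Gromov–Witten invariants at $q^\beta=z^\beta e^{\mu\cdot\beta}$.

**Remark 2.2.2.** The scheme $s^{-1}(0)\subset R_d^+$ is usually not a complete intersection. We therefore use the obstruction theory of the derived zero locus, as in [22] and [15, §2.3]. The results of [7, 27] are stated for complete intersections, a hypothesis that serves there to provide the perfect obstruction theory. We quote the wall-crossing formula without that hypothesis, as is done in [15] and, for stacks of sheaves, in [21]. It enters only in identifying the quasimap product with the Gromov–Witten product.

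The map $\kappa$ is surjective over $\mathbb F$, because the classes $\kappa(\tau_j)$ deform a basis. For a linear $D\in\mathcal H_d^0$, put $\partial_Dz^\beta=(D\cdot\beta)z^\beta$. Then $\mathsf V(D)=(D+u\partial_D)\mathsf V(1)$ and $\widehat{\mathsf V}(1)=I_0$. Comparing the coefficients of $u^1$ and $u^0$ gives
$$\kappa(D)=D+\partial_D\mu . \tag{2.3}$$

# Chapter 3. Hall Algebra Relations and their Solutions

Here we define a quotient of an ideal of $\mathcal H_d$ and identify it with $\mathbb F[\mathscr B]$.

## 3.1 The ideals $J_a$

Let $A\sqcup B$ be a splitting of the Chern roots of $\mathcal H_{a+b}$ into sets of sizes $a$ and $b$. Put
$$K(A,B)=\prod_i\frac{\prod_{x\in A_i,\,x'\in B_{i+1}}(x'-x)^3}{\prod_{x\in A_i,\,x'\in B_i}(x'-x)} .$$
For $\phi\in\mathcal H_a\otimes\mathcal H_b$, define the following sums over all splittings:
$$m(\phi)=\sum\phi(A,B)K(A,B),\qquad m'(\phi)=\sum\phi(A,B)K(B,A).$$
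Then $f*g=m(f\otimes g)$ is the Hall product of [17]. It is the pushforward from the space of representations with a subrepresentation of dimension $a$. We have $g*f=m'(f\otimes g)$. For homogeneous $\phi$,
$$\deg m'(\phi)=\deg m(\phi)+3h_{a+b}(a). \tag{3.1}$$

For a smooth locally closed $U\subset R_a$, invariant under $G_a$ and scaling, let
$$\mathscr H(U)=H^*_{G_a}\big(U,\ U\cap\{\mathrm{Re}\,W>0\}\big).$$
This is cohomology with support in $\{\mathrm{Re}\,W\le0\}$. So it has pullbacks and proper pushforwards along maps preserving $W$, and it has Gysin sequences.

It also has Künneth isomorphisms. Indeed, scaling the two factors of a product separately shows that
$$\{\mathrm{Re}(W_1+W_2)>0\}\subset\{\mathrm{Re}\,W_1>0\}\cup\{\mathrm{Re}\,W_2>0\}$$
is a homotopy equivalence. All these operations commute with forgetting the support.

**Definition 3.1.1.** Let $J_a\subset\mathcal H_a$ be the image of $\mathscr H(R_a)$. Let $\mathsf e_a\in\mathcal H_a$ be the Euler class of $E_a$, and write $\mathsf e=\mathsf e_d$.

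**Lemma 3.1.2.** *The space $J_a$ is a homogeneous, translation-stable ideal containing $\mathsf e_a$. Moreover $J_a*J_b\subset J_{a+b}$, and $J_{a+b}\subset J_a\otimes J_b$ inside $\mathcal H_a\otimes\mathcal H_b$.*

*Proof.* Translation is pullback along $G_a\times\mathbb C^\times\to G_a$, and the scalars act trivially on $R_a$. The class $\mathsf e_a$ is supported on $\{s=0\}\subset\{W=0\}$. The Hall product is defined on $\mathscr H$, which gives the first inclusion. Restriction to $R_a\times R_b$ and the Künneth isomorphism give the second. ∎

The next statement is a form of the wall-crossing theorem of [17, 9]. We recall the argument, which goes back to [3].

**Proposition 3.1.3.** *Let $\vartheta(a)=0$. Then $J_a\big/\sum_{\vartheta(b)<0}J_b*J_{a-b}$ is a quotient of $\mathscr H(R_a^{\vartheta\text{-ss}})$.*

*Proof.* Add the Harder–Narasimhan strata $S$ one at a time. For a stratum of type $(a^1,\dots,a^m)$ we have $\mathscr H(S)=\bigotimes_j\mathscr H(R_{a^j}^{\mathrm{ss}})$.

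The center of $\prod G_{a^j}$ acts trivially on $\prod R_{a^j}$, and with nonzero weights on the normal bundle of $S$. So the Euler class of that bundle acts injectively on $\mathscr H(S)$, and the Gysin sequences are short exact.

Hence restriction to the semistable locus is surjective in every dimension. Its kernel is filtered by the groups $\mathscr H(S)$ of the unstable strata. The piece $\mathscr H(S)$ is spanned by Hall products of lifts of classes from the $R_{a^j}^{\mathrm{ss}}$, and here $\vartheta(a^1)<0$. ∎

**Corollary 3.1.4.**

*(a) In the setting of Corollary 2.1.2, $J_a=\sum_{\vartheta(b)<0}J_b*J_{a-b}$.*

*(b) The classes $\mathsf e\tau_1,\dots,\mathsf e\tau_N$ form a basis of $J_d^0$ modulo the elements $m(\phi)$ with $\phi\in(J_a\otimes J_{d-a})^0$ and $\theta(a)<0$.*

*Proof.* Suppose a smooth variety $Z$ is projective over an affine cone contracted by scaling. Then $H^*(Z,\{\mathrm{Re}\,W>0\})$ is the cohomology of the vanishing cycle sheaf of $W$ on the central fiber. This is because scaling shrinks $Z$ into arbitrarily small neighborhoods of that fiber.

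In any fixed degree, $\mathscr H(R_a^{\mathrm{ss}})$ is computed on such a variety, namely a moduli space of framed representations with large framing [13]. In case (a), $W$ has no critical points on it by Corollary 2.1.2. So $\mathscr H(R_a^{\mathrm{ss}})=0$.

For (b), take $Z=R_d^{\theta\text{-ss}}/G_d$. By Lemma 2.1.1 the critical locus is $X$, and near $X$ the function $W$ is the hyperbolic quadratic form in $(p,s)$. Hence $\mathscr H(R_d^{\mathrm{ss}})$ is free of rank $N$ over $\mathbb Q[\sigma]$. The quotient in (b) therefore has dimension at most $N$.

On the other hand, restriction to $Y$ kills the elements $m(\phi)$, which are supported on the unstable locus. It sends the $\mathsf e\tau_j$ to the independent classes $\iota_*\tau_j$. ∎

## 3.2 Bethe equations

Define a character $c$ of $\mathbb Z^3/\mathbb Zd$ by $c^{\,a}=(-1)^{d_0a_2+d_2a_0}z^{-a}$. Its values $c_i$ on the unit vectors satisfy
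$$y_i=(-1)^{d_i+d_{i+1}-1}c_i^{-1}.$$
The element $c^\delta$ is transcendental over $\mathbb Q$.

**Definition 3.2.1.** Let $\mathcal R\subset J_d\otimes\mathbb F$ be the span of the elements
$$\rho_a(\phi)=m(\phi)-c^{\,a}m'(\phi),\qquad\phi\in J_a\otimes J_{d-a}.$$

The maps $\rho_a$ are $\mathcal H_d$-linear and commute with translation. So $\mathcal R$ is a translation-stable ideal, and $\mathcal R^0$ is spanned by the $\rho_a(\phi)$ with invariant $\phi$.

We regard $\mathrm{Spec}\,\mathcal H_d$ as the space of triples of monic polynomials $Q_i$. Let $\mathcal U$ be the open set where they are pairwise coprime.

**Proposition 3.2.2.** *The $\mathcal H_d\otimes\mathbb F$-module $(J_d\otimes\mathbb F)/\mathcal R$ is supported in $\mathcal U$.*

*Proof.* Work over $\overline{\mathbb F}$, and complete at a point outside $\mathcal U$. Let $\xi_1,\xi_2,\dots$ be the distinct roots of $Q_0Q_1Q_2$ at this point. Let $d^1,d^2,\dots\in\mathbb N^3$ be their multiplicities. We may assume that $d'=d^1$ has at least two nonzero entries.

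The completed ring is the completion of $\bigotimes_j\mathcal H_{d^j}$, which we grade by degree in the variables $x-\xi_j$. We must show $\widehat J_d=\widehat{\mathcal R}$.

*Step 1: the completed ideal.* We claim that $\widehat J_d$ is generated by $J_{d'}\otimes J''$, where $J''=\bigotimes_{j>1}J_{d^j}$. One inclusion is the last statement of Lemma 3.1.2.

For the other, complete the product map $\bigotimes_j J_{d^j}\to J_d$. Its source splits into summands, one for each way of distributing the roots among the factors. On the summand that gives the $j$th cluster to the $j$th factor, the map is multiplication by a unit. The same description holds in every dimension vector.

*Step 2: local relations.* Let $a\le d'$. Complete $\rho_a$, and restrict it to the summand on which all roots in $A$ lie in the first cluster. Let $C$ be the set of roots in the other clusters, so that $K(A,C)$ is a unit. By Step 1, $\widehat{\mathcal R}$ contains
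$$\big(m(\phi)-c^{\,a}m'(\phi\,U)\big)f,\qquad\phi\in J_a\otimes J_{d'-a},\quad f\in J''. \tag{3.2}$$
Here $m$ and $m'$ are taken inside the first cluster, and
$$U=\frac{K(C,A)}{K(A,C)}=\prod_i\prod_{x\in A_i}U_i(x),\qquad U_i(x)=\pm\frac{\prod_{x'\in C_{i-1}}(x-x')^3}{\prod_{x'\in C_{i+1}}(x-x')^3}.$$
Let $\tilde c_i$ be the value of $c_iU_i$ at our point. Since $U_0U_1U_2=\pm1$, we have $\tilde c^{\,\delta}=\pm c^\delta$.

Take $\phi$ and $f$ homogeneous. By (3.1), the term of (3.2) in the lowest possible degree is
$$m(\phi)f\quad\text{if }h_{d'}(a)>0,\qquad\big(m(\phi)-\tilde c^{\,a}m'(\phi)\big)f\quad\text{if }h_{d'}(a)=0. \tag{3.3}$$
Ideals of a complete local ring are closed. So it suffices to show that these terms span $J_{d'}\otimes J''$.

*Step 3: spanning.* If $\tilde c^{\,d'}\ne1$, take $a=d'$ and we are done. Otherwise $d'\notin\mathbb Z\delta$, since $\tilde c^{\,\delta}$ is transcendental.

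Choose a real valuation on $\overline{\mathbb F}$ that is trivial on $\mathbb Q$ and positive on $\tilde c^{\,\delta}$. Let $\eta'(a)$ be the valuation of $\tilde c^{\,a}$. Then $\eta'(d')=0$ and $\eta'(\delta)>0$.

By Corollary 3.1.4(a), $J_{d'}$ is spanned over $\mathbb Q$ by the $m(\phi)$ for which either $h_{d'}(a)>0$, or $h_{d'}(a)=0$ and $\eta'(a)>0$. The corresponding terms (3.3) are congruent to $m(\phi)f$ modulo the maximal ideal of the valuation ring. Each graded piece is finite dimensional, so these terms span it over $\overline{\mathbb F}$. ∎

**Theorem 3.2.3.** *The map $\tau\mapsto\mathsf e\tau$ induces an isomorphism $\mathbb F[\mathscr B]\cong(J_d^0\otimes\mathbb F)/\mathcal R^0$. In particular, $\mathbb F[\mathscr B]$ is a quotient of $\mathcal H^0_d\otimes\mathbb F$.*

*Proof.* Over $\mathcal U$ the classes $\mathsf e$ and $\mathsf e_a\otimes\mathsf e_{d-a}$ are units. So there we may replace each $J$ by $\mathcal H$.

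Let $a$ be the $i$th unit vector. Then $\mathcal H_a\otimes\mathcal H_{d-a}=\mathcal H_d[x]/(Q_i)$, and
$$\rho_a(\phi)=-c_i\sum_{Q_i(x)=0}\phi(x)\,\frac{Q_{i-1}(x)^3-y_iQ_{i+1}(x)^3}{Q_i'(x)} .$$
The residue pairing on $\mathcal H_d[x]/(Q_i)$ is perfect. So these elements generate the ideal expressing the $i$th condition in (1.1).

Now let $a=a'+a''$ with $a'$ a unit vector. Over $\mathcal U$, the product $\mathcal H_{a'}\otimes\mathcal H_{a''}\to\mathcal H_a$ is surjective, because the numerator of $K$ is a unit and the residue pairing is perfect. We also have
$$\rho_a\big((f*f')\otimes g\big)=\rho_{a'}\big(f\otimes(f'*g)\big)+c^{\,a'}\rho_{a''}\big(f'\otimes(g*f)\big).$$
By induction on $a$, the relations for unit vectors generate $\mathcal R$ over $\mathcal U$.

By Proposition 3.2.2, the quotient module has closed support contained in $\mathcal U$. It is therefore the coordinate ring of (1.1), with generator $\mathsf e$. Taking translation invariants finishes the proof. ∎

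# Chapter 4. Quantum Cohomology

We show that the vertex satisfies a deformation of the relations $\rho_a$, and deduce the main theorem.

## 4.1 Relations for the vertex with descendants

For $k\in\mathbb Z$, let
$$[\omega]_k=\frac{\prod_{j\le k}(\omega+ju)}{\prod_{j\le0}(\omega+ju)} .$$
This symbol satisfies
$$[\omega]_{k+l}=[\omega]_k[\omega+ku]_l,\qquad[\omega]_k[-\omega]_{-k}=(-1)^k\frac{\omega+ku}{\omega}. \tag{4.1}$$
For $f\in\mathcal H_d^0$, define
$$\widetilde{\mathsf V}(f)=\sum_\lambda c^{-\deg\lambda}\,\Gamma_\lambda\,f(x+\lambda u),\qquad\Gamma_\lambda=\frac{\prod_\alpha[\alpha]_{\alpha(\lambda)}}{\prod_\omega[\omega]_{\omega(\lambda)}} .$$
Here $\alpha$ runs over the roots of $G_d$, and $\omega$ over the weights of $R_d$. We first sum over each Weyl orbit of $\lambda$, and then restrict to $Y$.

Expanded in $u^{-1}$, $\Gamma_\lambda$ is a series with polynomial coefficients times
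$$\prod_{\omega\in R^+,\,\omega(\lambda)<0}\omega\ \Big/\prod_{\alpha(\lambda)<0}\alpha .$$
So each orbit sum is a pushforward along $F_\lambda\to Y$, and it vanishes when $F_\lambda$ is empty. Thus $\widetilde{\mathsf V}(f)$ is a well-defined element of $H^*(Y)\otimes\Lambda((u^{-1}))$.

**Lemma 4.1.1.** *We have $\widetilde{\mathsf V}(\mathsf e\tau)=\iota_*\mathsf V(\tau)$.*

*Proof.* This is the localization computation of [25]. The virtual tangent space is $H^\bullet(\mathbb P^1,R^+-\mathrm{Lie}(G_d/\mathbb C^\times)-E)$, and $\tau(\mathscr V|_0)=\tau(x+\lambda u)$. Consider a weight $\omega$ of degree $k$ under $\lambda$.

Including the pushforward to $Y$, a weight of $R^+$ contributes $[\omega]_k^{-1}$, and a root contributes $[\omega]_k$. Including the virtual class of the fixed locus, a weight of $E$ contributes
$$\omega[\omega]_k=(-1)^k\frac{\omega+ku}{[-\omega]_{-k}} .$$
These last factors multiply to $\mathsf e(x+\lambda u)$, times the part of $\Gamma_\lambda$ coming from $E^*$, times the sign that turns $z^{\deg\lambda}$ into $c^{-\deg\lambda}$. ∎

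**Lemma 4.1.2.** *Let $\phi\in(\mathcal H_a\otimes\mathcal H_{d-a})^0$, and put $\phi^u(A,B)=\phi(A-u,B)$. Then*
$$\widetilde{\mathsf V}\big(m(\phi)-c^{\,a}m'(\phi^u)\big)=0 .$$

*Proof.* Fix $\lambda$ and a splitting $A\sqcup B$. Let $\lambda^+$ be obtained from $\lambda$ by adding $1$ on $A$. This lowers by one the degree of each weight from $A$ to $B$, and raises by one the degree of each weight from $B$ to $A$. Hence
$$\Gamma_\lambda\,K(A,B)\big|_{x+\lambda u}=\Gamma_{\lambda^+}\,K(B,A)\big|_{x+\lambda^+u} .$$
Also $\phi(x+\lambda u)=\phi^u(x+\lambda^+u)$ and $\deg\lambda^+=\deg\lambda+a$. So the two sums agree term by term.

To justify the rearrangement, group the terms into Weyl orbits of pairs $(\lambda,A)$. Each orbit sum is a pushforward from a flag bundle over $F_\lambda$. So only finitely many are nonzero in each degree. ∎

## 4.2 The main theorem

Let $\mathcal J=J_d^0\otimes\Lambda[u]$. Let $\mathcal R_u\subset\mathcal J$ be the $\Lambda[u]$-span of the elements $m(\phi)-c^{\,a}m'(\phi^u)$ with $\phi\in(J_a\otimes J_{d-a})^0$. They lie in $\mathcal J$ by Lemma 3.1.2, and they reduce to the $\rho_a(\phi)$ at $u=0$.

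**Lemma 4.2.1.** *The classes $\mathsf e\tau_1,\dots,\mathsf e\tau_N$ generate $\mathcal J/\mathcal R_u$ over $\Lambda[u]$.*

*Proof.* We induct on the degree in the Chern roots. By Corollary 3.1.4(b), each graded piece of $J_d^0$ is spanned by some of the $\mathsf e\tau_j$ and by elements $m(\phi)$ with $\theta(a)<0$.

If $h(a)<0$, then $m'(\phi^u)$ has lower degree than $m(\phi)$, by (3.1). If $h(a)=0$, then $\eta(a)<0$. In that case the relation is $m(\phi)\pm w^km'(\phi)$ with $k>0$, up to terms of lower degree. Nakayama's lemma over $\mathbb Q[[w]]$ completes the induction step. ∎

**Theorem 4.2.2.** *The map $\kappa$ induces an isomorphism $\mathbb F[\mathscr B]\to QH^*(X)\otimes\mathbb F$.*

*Proof.* Let $\tau\in\mathcal H_d^0\otimes\mathbb F$ vanish on $\mathscr B$. By Theorem 3.2.3, $\mathsf e\tau\in\mathcal R^0$. After clearing denominators, $\mathsf e\tau\in\mathcal R_u+u\mathcal J$.

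By Lemma 4.2.1, there is $\tau'\in\mathcal H_d^0\otimes\Lambda[u]$ with
$$\mathsf e(\tau-u\tau')\in\mathcal R_u .$$
Lemmas 4.1.1 and 4.1.2 give $\iota_*\mathsf V(\tau-u\tau')=0$. Since $\iota_*$ is injective, $\mathsf V(\tau)=u\mathsf V(\tau')$.

Apply $\Psi$ and set $u=0$, which Theorem 2.2.1(a) allows. We obtain $\kappa(\tau)=0$. So $\kappa$ induces a surjective ring homomorphism $\mathbb F[\mathscr B]\to QH^*(X)\otimes\mathbb F$.

The target has dimension $N$. The source has dimension at most $N$, by Theorem 3.2.3 and Lemma 4.2.1 at $u=0$. ∎

## 4.3 The mirror map in higher rank

**Proposition 4.3.1.** *If $r\ge2$ and $\gcd(r,c_1)=1$, then $I_0=1$ and $\mu=0$.*

*Proof.* Only degrees with $h(\beta)=0$ contribute to $I_0$ and $\mu$. Consider a nonempty fixed locus for $X$ of such a degree $\beta\ne0$, of type $(a^1,\dots,a^m)$. By (2.1), each $a^j$ is the dimension of an $h$-semistable module.

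By coprimality, the integer vectors in $\ker h$ are the $kd+l\delta$ with $k,l\in\mathbb Z$. We have $-r<c_1<0$, so the coefficients of $h$ at the vertices $2$ and $0$ are positive and negative respectively.

If $k<0$, the vector $a=kd+l\delta$ has $a_0>a_1$ and $a_2>a_1$. By Lemma 2.1.1, no $h$-stable module has this dimension. So every $a^j$ has $k\ge0$.

Since $\sum a^j=d$, exactly one $a^j$ has $k=1$. The others are multiples of $\delta$, with sum $l\delta$ for some $l\ge1$.

Now $\langle\delta,\delta\rangle=0$ and $\langle\delta,d\rangle=\langle d,\delta\rangle=-r$. So the virtual dimension of the fixed locus is less than $\dim X$ by
$$-\sum_{i<j}\langle a^i,a^j\rangle=rl\ge2 .$$
Its contribution to $\mathsf V(1)$ is homogeneous of degree zero, so it is $O(u^{-2})$. ∎

Together with (2.3), this completes the proof of Theorem 1.0.2.

# Chapter 5. Hilbert Scheme of Points in the Projective Plane

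Let $X=\mathrm{Hilb}^n(\mathbb P^2)$ with $n\ge2$. We take $z^\beta=v^{H\cdot\beta}w^{H'\cdot\beta}$, so that $w=z^\delta$. Put $t=-w$.

## 5.1 Computation of the mirror map

**Proposition 5.1.1.** *We have $I_0=(1-t^n)^{1-n}$ and $\mu=3H\log\dfrac{1-t}{1-t^n}$.*

*Proof.* The vertex is $SL_3$-equivariant. We restrict it to a torus fixed point $Z$, the curvilinear subscheme of length $n$ along the first axis of an affine chart.

Let $t_1,t_2$ be the weights of the affine coordinates, and put $\hbar=-t_1-t_2$. Then $H|_Z=n\hbar/3$ and $(H'-(n-1)H)|_Z=\binom n2t_1$. So $\mu$ is determined by $\mu|_Z$. This is a linear form in $t_1$ and $\hbar$, so we may compute modulo $\hbar^2$ with $t_1$ fixed.

*Fixed quasimaps.* Suppose $h(\beta)=0$. The equation of the line at infinity gives a generically invertible map $\mathscr V_0\to\mathscr V_1$ between bundles of equal degree. It is therefore an isomorphism.

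The weights of $V_1$ at $Z$ are $\xi_i=it_1$ for $0\le i<n$. Those of $V_2$ are the $\xi_k$ with $k\ge1$. The fixed quasimaps over $Z$ are
$$\mathscr V_1=\bigoplus_i\mathcal O(\lambda_i),\qquad\mathscr V_2=\bigoplus_{k\ge1}\mathcal O(\lambda_k+\gamma_k),\qquad0=\lambda_0\le\dots\le\lambda_{n-1},\quad\gamma_k\ge0 .$$
Write $\xi_{ij}=\xi_i-\xi_j$, and similarly $\lambda_{ij}$ and $\gamma_{kl}$. By (4.1), such a quasimap contributes $w^{|\lambda|+n|\gamma|}C_\lambda L_\gamma(\xi+\lambda u)$, where
$$C_\lambda=\prod_{i,j}\frac{[\xi_{ij}]_{\lambda_{ij}}[\xi_{ij}+\hbar]_{\lambda_{ij}}}{[\xi_{ij}-t_1]_{\lambda_{ij}}[\xi_{ij}-t_2]_{\lambda_{ij}}}\prod_{i\ge1}\frac1{[\xi_i]_{\lambda_i}[\hbar-\xi_i]_{-\lambda_i}},$$
$$L_\gamma(\xi)=\prod_{k,l\ge1}[\xi_{kl}]_{\gamma_{kl}}\prod_{k\ge1,\ i\ge0}\frac{[\xi_{ki}+\hbar]_{\gamma_k}}{[\xi_{ki}]_{\gamma_k}} .$$

*The sum over $\gamma$.* This is a sum of the kind transformed by Kajihara [16]. We need it only to first order. Let $T=t^n$ and $Q(x)=\prod_{i\ge0}(x-\xi_i)$.

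By (4.1), the first product in $L_\gamma$ is $(-1)^{n|\gamma|}$ times a ratio of Vandermonde determinants. Hence $\sum w^{n|\gamma|}L_\gamma=\det\mathcal A$, where $\mathcal A$ acts on polynomials $f$ of degree less than $n-1$ by
$$(\mathcal Af)(\xi_k)=\sum_{j\ge0}T^jf(\xi_k+ju)\prod_{l=1}^j\frac{Q(\xi_k+lu+\hbar)}{Q(\xi_k+lu)},\qquad k\ge1 .$$
Write $\mathcal A=\mathcal A_0+\hbar\mathcal A_1+\cdots$. Then $\mathcal A_0=(1-Te^{u\partial})^{-1}$, so $\det\mathcal A_0=(1-T)^{1-n}$ for any values of the $\xi_i$. Moreover
$$(\mathcal A_1\mathcal A_0^{-1}f)(\xi_k)=\sum_{l\ge1}T^l\,\frac{Q'}{Q}(\xi_k+lu)\,f(\xi_k+lu).$$
At $\lambda=0$, put $\bar Q=Q/x$ and take the trace in the Lagrange interpolation basis:
$$\mathrm{Tr}\,\mathcal A_1\mathcal A_0^{-1}=\sum_{l\ge1}\frac{T^l}{lu}\sum_{k\ge1}\frac{Q'(\xi_k+lu)}{(\xi_k+lu)\,\bar Q'(\xi_k)}=-\frac nu\log(1-T)+O(u^{-2}).$$
The last equality holds because the inner sum is a divided difference of order $n-2$ of $Q'(x)/x=nx^{n-2}+\cdots$.

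*The sum over $\lambda$.* Each strict step $\lambda_{j-1}<\lambda_j$ gives $C_\lambda$ a simple zero at $\hbar=0$, from the factor $[\hbar]^{-1}_{\lambda_{j-1}-\lambda_j}$. No other factor has a zero or pole there. So we only need $\lambda=0$ and the $\lambda$ with one step, from $0$ to $m$ at the index $\ell$.

Put $\varphi(j)=1+mu/(jt_1)$. To first order in $\hbar$, (4.1) turns the first product in $C_\lambda$ into
$$\prod_{i\ge\ell>j}\frac{\varphi(i-j)^2}{\varphi(i-j-1)\,\varphi(i-j+1)},$$
with $1/\varphi(0)$ replaced by $-\hbar/(mu)$. The second product becomes $\prod_{i\ge\ell}(-1)^m/\varphi(i)$. After telescoping,
$$w^{|\lambda|}C_\lambda=-\frac{\hbar\,t^{m(n-\ell)}}{mu}\cdot\frac{\varphi(n-\ell)}{\varphi(\ell+1)\cdots\varphi(n)} .$$
This is $O(u^{-2})$ unless $\ell=n-1$. In that case its leading term is $-n\hbar t^m/(mu)$.

Adding the contributions, we find modulo $\hbar^2$ that
$$\mathsf V(1)|_Z=(1-t^n)^{1-n}\left(1+\frac{n\hbar}{u}\log\frac{1-t}{1-t^n}+O(u^{-2})\right).$$
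Since $n\hbar=3H|_Z$, the proposition follows. ∎

## 5.2 The quantum ring

*Proof of Theorem 1.0.3.* Proposition 5.1.1 gives $q_1=v/g^3$ and $q_2=w$. We have $z_0=v^{-1}$, $z_1=vw^{1-n}$ and $z_2=w^n$. Hence
$$y_0=P^{-1},\qquad y_1=-Pt^{1-n},\qquad y_2=t^n ,$$
and (1.1) becomes the system in the statement. By (2.3), $\kappa(H)=H$ and $\kappa(H')=H'-3t\frac{g'}{g}H$. Now apply Theorem 4.2.2. ∎

**Example 5.2.1.** Let $n=2$ and normalize $Q_2=x$. Solving the equations gives nine points, indexed by cube roots $\alpha^3=q_1$ and $\zeta^3=-q_2$. At these points
$$H=\alpha(1-\zeta+\zeta^2),\qquad H'=\alpha\,\zeta(2\zeta-1).$$
With $f=q_2/(1-q_2)$, these values satisfy
$$H'^3=9f^2H'H^2-(9f^2-2f)H^3+q_1q_2(q_2-1),$$
$$(1-18f)H^3-3(1-6f)H'H^2+6H'^2H=q_1(q_2-1)^2 .$$
This recovers the presentation found by Graber [14].
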